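\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Surface singularities with exotic Milnor fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Akhmedov and Ozbagci showed that the canonical contact structure on a singularity link can have infinitely many exotic Stein fillings. We show that exotic smooth structures occur even among the Milnor fibers of a single singularity. For every $N$, we construct normal complex surface singularities with $N$ smoothings whose Milnor fibers are simply-connected and homeomorphic relative to the boundary, although no two of them have diffeomorphic interiors. The links are rational homology spheres. The singularities can be chosen to be cyclic quotients of Brieskorn singularities, or to have geometric genus one.
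\end{abstract}

\maketitle

\section{Introduction}

Every smoothing of a normal complex surface singularity has a Milnor fiber, which is a Stein filling of the canonical contact structure $\xi_{can}$ on the link \cite{cnp}. Its diffeomorphism type depends only on the component of the semiuniversal base in which the smoothing lies. Thus a singularity has finitely many Milnor fibers, and a complete intersection has only one. A singularity with two different Milnor fibers was found by Pinkham \cite{pin}.

In this paper, we settle the question of whether two Milnor fibers of one singularity can be \emph{exotic}, that is, homeomorphic but not diffeomorphic. To the best of our knowledge, no example was known. Infinite families are ruled out by the finiteness just mentioned, and we show that there is no other bound. We write $\mu_n(1,q,0)$ for the group of $n$-th roots of unity acting on $\C^3$ by $\zeta\cdot(x,y,w)=(\zeta x,\zeta^qy,w)$.\\

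\noindent{\bf Theorem 4.4.} \emph{For every $N\geq 2$ there are coprime integers $n>q>0$ with the following property. For each $m\geq3$ prime to $2n$, the singularity
$$\{x^{4n}+y^{4n}=w^m\}/\mu_n(1,q,0)$$
has $N$ simply-connected Milnor fibers which are homeomorphic relative to the boundary and have pairwise non-diffeomorphic interiors. Its link is a Seifert fibered rational homology sphere.}\\

\noindent{\bf Theorem 5.1.} \emph{For every $N\geq2$ there is a normal surface singularity of geometric genus one, whose link is a rational homology sphere, with $N$ simply-connected Milnor fibers which are homeomorphic relative to the boundary and have pairwise non-diffeomorphic interiors.}\\

\noindent{\bf Theorem 5.2.} \emph{The singularity $\{x^{101}+y^{101}=w^2\}/\mu_{101}(1,27,0)$ has two simply-connected Milnor fibers with $b_2=104$ which are homeomorphic but not diffeomorphic.}\\

These results may be compared with the cases where the Milnor fibers are understood. For cyclic quotient singularities they are exactly the Stein fillings classified by Lisca \cite{lis}, as shown by N\'emethi and Popescu-Pampu \cite{npp}; see \cite{ppsu} for the other quotient singularities. In that work, and in the study of sandwiched singularities in \cite{npp2}, different Milnor fibers are told apart by homological data attached to a cap.

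For general Stein fillings, on the other hand, exotic families are plentiful. The first infinite ones are due to Akhmedov, Etnyre, Mark and Smith \cite{aems}. Akhmedov and Ozbagci \cite{ao} obtained such families for the canonical contact structures on Seifert fibered singularity links, and later realized every finitely presented fundamental group \cite{ao2}. These fillings come from knot surgery and are not attached to any deformation of the singularity. In fact Stein fillings are much more flexible than Milnor fibers. Even links of rational singularities have Stein fillings that do not come from smoothings \cite{ps}, and the Milnor fibers bounded by a given link have bounded topology, whereas its Stein fillings need not \cite{bnp}.

We take two ingredients from \cite{ao}. There one takes a fiber sum of Lefschetz fibrations and changes the interior by a surgery which leaves the boundary open book alone. Boyer's work \cite{boy} then controls the homeomorphism type. Control of the diffeomorphisms of the Seifert fibered boundary allows gauge theory to separate the fillings. We use Boyer's work for all three theorems, and control of the boundary for Theorem~\ref{small}. We have to carry out our construction inside a flat family. We perform rational blowdowns \cite{fs} in the resolution of a cyclic quotient singularity $Z$, and these are realized by smoothings of $Z$ \cite{ksb}. A fiber sum is realized by the suspension $w^m=f$ of a function $f$ on $Z$, as in \cite{kn}. The point is that the fiber sum makes the intersection form indefinite, which erases the topological differences between the Milnor fibers of $Z$, while it preserves the divisibility of the first Chern class.

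Finally, two ideas used to detect the smooth structures are borrowed from other settings. Divisibility of the canonical class is a classical way of distinguishing homeomorphic projective surfaces \cite{fmm,sal}. The use of the adjunction inequality to detect exotic Stein domains goes back to Akbulut and Matveyev \cite{am}.

\section{Stein fillings of Seifert fibered singularity links}

We need two results of Lisca and Mati\'c, both proved by closing up a Stein domain to a projective surface. For the first see \cite[Theorem 11.4.7]{gs}, and for the second see \cite[Theorem 1.2]{lm}.

\begin{theorem}\label{LM}
\emph{(a)} A smoothly embedded, homologically nontrivial sphere $S$ in a Stein surface $W$ satisfies $S\cdot S+|\langle c_1(W),S\rangle|\leq-2$.

\emph{(b)} If two Stein structures on a compact $4$-manifold induce isotopic cooriented contact structures on the boundary, then they have the same first Chern class.
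\end{theorem}

The next statement, which is used for Theorem~\ref{small}, is our counterpart of \cite[Propositions 2.1 and 3.1]{ao}.

\begin{proposition}\label{rigid}
Let $Y$ be the link of a weighted homogeneous normal surface singularity, and suppose that the base orbifold of its Seifert fibration is hyperbolic. If $\psi\colon W\to W'$ is a diffeomorphism between Stein fillings of $(Y,\xi_{can})$, then $\psi^*c_1(W')=\pm c_1(W)$.
\end{proposition}

\begin{proof}
Let $R$ generate the circle action on $Y$. Since $\xi_{can}$ is invariant and transverse to $R$, it is the kernel of a contact form $\alpha$ whose Reeb field is $R$. The restriction of $\psi$ to $Y$ is isotopic to a fiber-preserving diffeomorphism $\varphi$, by \cite{wal} if $Y$ is Haken and by \cite{sco,bo} otherwise. The Euler number of the fibration is nonzero, so $\varphi$ preserves the orientation of $Y$.

Put $\beta=\pm\varphi^*\alpha$, with the sign chosen so that $\beta(R)>0$. Both $d\alpha$ and $d\beta$ have kernel spanned by $R$. As $\alpha\wedge d\alpha$ and $\beta\wedge d\beta$ are positive, these two $2$-forms orient the planes transverse to $R$ in the same way. Hence $(1-s)\alpha+s\beta$ is a contact form for all $s\in[0,1]$. By Gray's theorem, the pullback under $\psi$ of the Stein structure of $W'$, or of its conjugate, induces a contact structure isotopic to the one induced by $W$. Now apply Theorem~\ref{LM}(b).
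\end{proof}

\section{Extending homeomorphisms}

In our examples the boundary depends on $N$, so it is not enough to know that there are finitely many homeomorphism types, as it was in \cite{ao}. We use the following criterion instead.

\begin{proposition}\label{homeo}
Let $Y$ be a rational homology sphere such that $H_1(Y;\Z)$ is generated by $\gamma$ elements. Let $W$ and $W'$ be smooth, compact, oriented, simply-connected $4$-manifolds with boundary $Y$. Suppose that their intersection forms are odd and indefinite, and have the same signature and the same rank, which is at least $\gamma+4$. Then the identity of $Y$ extends to a homeomorphism $W\to W'$.
\end{proposition}

\begin{proof}
Let $L$ and $L'$ be the intersection lattices. The exact sequences of the pairs identify both $L^*/L$ and $L'^*/L'$, with their discriminant bilinear forms, with $H_1(Y;\Z)$ and its linking form (up to a universal sign). Consider an odd indefinite lattice whose rank exceeds the number of generators of its discriminant group by at least four. By Nikulin \cite[\S1.16]{nik}, such a lattice is determined by its rank, signature and discriminant bilinear form, and every isometry of that form is induced by an isometry of the lattice. So there is an isometry $L\to L'$ inducing the identity of $H_1(Y;\Z)$.

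By Boyer \cite[Theorem 0.7 and Proposition 0.8]{boy}, when $H_1(Y;\Q)=0$ such an isometry is realized by a homeomorphism extending the identity, provided that the Kirby--Siebenmann invariants agree. Here both of them vanish.
\end{proof}

\section{Singularities with simply-connected exotic Milnor fibers}

Let $Z=\C^2/\mu_n$, where $\zeta\cdot(x,y)=(\zeta x,\zeta^qy)$ and $n>q>0$ are coprime. The exceptional divisor of the minimal resolution $\widetilde Z$ is a chain of spheres. If their self-intersections are $-e_1,\dots,-e_r$, then $n/q=[e_1,\dots,e_r]$ as a Hirzebruch--Jung continued fraction, and every chain with all $e_i\geq2$ occurs. Let $K$ be the canonical class of $\widetilde Z$, so that $K\cdot E=-E\cdot E-2$ for each exceptional curve $E$.

For $p\geq2$, let $C_p$ be the chain $[p+2,2,\dots,2]$ of length $p-1$. Its neighborhood has boundary $L(p^2,p-1)$. The rational blowdown \cite{fs} replaces this neighborhood by a rational homology ball $B_p$ with $H_1(B_p;\Z)=\Z/p$.

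Suppose that some subchains of $\widetilde Z$ of the form $C_p$ have been chosen, no two of which meet. For a remaining exceptional curve $E$, let $\widehat E\in H_2(\widetilde Z;\Q)$ be its projection to the orthogonal complement of the chosen chains. It is the sum of $E$ and a combination of the curves in the chosen chains meeting $E$. The coefficients do not depend on $E\cdot E$, and their denominators divide the corresponding numbers $p^2$.

\begin{lemma}\label{blow}
Suppose that at least one of the two end curves of $\widetilde Z$ remains. Then the rational blowdown $M$ of $\widetilde Z$ along the chosen chains is the Milnor fiber of a smoothing of $Z$. It is simply-connected and negative definite, and $b_2(M)$ is the number of remaining curves. If a prime $\ell$ divides none of the numbers $p$, then $c_1(M)$ is divisible by $\ell$ if and only if $K\cdot\widehat E\equiv0\pmod\ell$ for every remaining curve $E$.
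\end{lemma}

\begin{proof}
Contracting the chosen chains gives a partial resolution of $Z$ with singularities $\frac1{p^2}(1,p-1)$ and nef canonical class, that is, an M-resolution. A general $\Q$-Gorenstein smoothing of it blows down to a smoothing of $Z$ with the same general fiber \cite[Theorem 3.9]{ksb}, \cite{bc}. The Milnor fiber is obtained by replacing a neighborhood of each singular point by the local Milnor fiber $B_p$; see also \cite{ppsu}. Let $U$ be the part common to $M$ and $\widetilde Z$. The family is smoothly trivial over $U$, so $c_1(M)|_U=-K|_U$.

Since $M$ is Stein, $\pi_1(\partial M)\to\pi_1(M)$ is onto. The first group is generated by the meridian of either end curve, and the meridian of a remaining curve bounds a normal disk in $U$. Hence $\pi_1(M)=1$.

With coefficients in $\Q$, or in the localization $\Z_{(\ell)}$, each $B_p$ is acyclic and its boundary is a homology sphere. So $H_2(M)\cong H_2(U)$ is the orthogonal complement of the chosen chains in $H_2(\widetilde Z)$, and the classes $\widehat E$ form a basis of it. The other assertions follow, because $H^2(M;\Z)=\operatorname{Hom}(H_2(M;\Z),\Z)$.
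\end{proof}

Let $f$ be a function on $Z$ which defines a reduced curve through the singular point, and let $m\geq2$. The \emph{suspension}
$$X(f,m)=\{(z,w)\in Z\times\C : w^m=f(z)\}$$
is Cohen--Macaulay with an isolated singularity, hence normal. Let $F$ be the Milnor fiber of the function $f$ on $Z$. It is connected, being a page of an open book on the link of $Z$.

\begin{proposition}\label{susp}
A smoothing of $Z$ with simply-connected Milnor fiber $M$ gives rise to a smoothing of $X(f,m)$ whose Milnor fiber $W$ has the following properties.
\begin{enumerate}
\item $W$ is simply-connected and $b_2(W)=m\,b_2(M)+(m-1)\,b_1(F)$.
\item $H_1(\partial W;\Z)$ is generated by $b_1(F)$ elements.
\item There is an orientation-preserving smooth embedding $M\to W$.
\item $c_1(W)$ and $c_1(M)$ are divisible by the same integers.
\end{enumerate}
\end{proposition}

\begin{proof}
Realize the smoothing as a family $Z_t$ in some $\C^e$, and extend $f$ to a neighborhood of $0\in\C^e$. The critical values of the map $(t,f)$ on the total space lie on a germ of a plane curve. So for a general constant $\kappa$, zero is a regular value of $g=f-\kappa t$ on $Z_t$ for all small $t\neq0$. The equation $w^m=g$ in $Z_t\times\C$ then defines a smoothing of $X(f,m)$.

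The function $|z|^2$ vanishes on $X(f,m)$ only at the singular point, so it may be used to cut out the Milnor fiber \cite[Chapter 2]{loo}. Thus for a small ball $B\subset\C^e$ and a much smaller $t\neq0$ we have
$$M=Z_t\cap B,\qquad W=\{(z,w)\in M\times\C: w^m=g(z)\}.$$
Let $\pi\colon W\to M$ be the projection. Since $W$ is a regular level set of a holomorphic function on $M\times\C$, its interior is Stein and
\begin{equation}\label{chern}
c_1(W)=\pi^*c_1(M).
\end{equation}

We recall two standard facts about the Milnor fibration of $f$ \cite{mil,le}. For small $\eta>0$, the curves $Z\cap\{f=s\}$ with $|s|\leq\eta$ are transverse to $\partial B$. Moreover, $Z\cap B\cap\{|f|\geq\eta\}$ carries a vector field along which both $|z|$ and $|f|$ increase. These are open conditions on compact sets that avoid the singular point, so they also hold for $g$ on $Z_t$ once $t$ is small enough. After rounding corners, we may therefore replace $M$ by the tube $M\cap\{|g|\leq\eta\}$, and $W$ by the preimage of the tube.

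Now $g$ maps $M$ to the disk $\Delta=\{|s|\leq\eta\}$, and it is a bundle with fiber $F$ away from finitely many nonzero critical values. The map $w$ on $W$ is the pullback of $g$ under $w\mapsto w^m$. In particular $\partial W$ has an open book with page $F$, which proves (2).

Choose a disk $\Delta'\subset\Delta$ with $0$ on its boundary and all critical values in its interior. Then $M'=g^{-1}(\Delta')$ is a deformation retract of $M$ and is diffeomorphic to $M$. The preimage of $\Delta'$ under $w\mapsto w^m$ consists of $m$ disks meeting only at $0$. Hence $W$ deformation retracts onto the union of $m$ copies of $M'$ glued along the fiber $F$ over $0$. Van Kampen's theorem and a count of Euler characteristics give (1). Any one of the copies gives an embedding $\iota\colon M\to W$ as in (3), with $\pi\circ\iota$ homotopic to the identity. Together with \eqref{chern} this shows that $\iota^*c_1(W)=c_1(M)$, and (4) follows.
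\end{proof}

After a small perturbation, $g$ is a Lefschetz fibration on $M$ and $W$ is its $m$-fold fiber sum. Changing the smoothing of $Z$ changes the vanishing cycles, but not the open book on the boundary.

We also have to compute the geometric genus $p_g$ of a suspension. Let
$$\Lambda=\{(\alpha,\beta)\in\Z^2:\alpha+q\beta\equiv0\pmod n\},$$
and write $\chi^u=x^\alpha y^\beta$ for $u=(\alpha,\beta)\in\Lambda$. Let $\Lambda^+$ be the set of points of $\Lambda$ with both coordinates positive. The Newton polygon $\Gamma$ of $f$ is the convex hull of the sets $u+\R^2_{\geq0}$, where $\chi^u$ occurs in $f$. We call $f$ \emph{nondegenerate} if $\Gamma$ meets both axes and the part of $f$ on each compact edge defines a reduced curve in $(\C^*)^2$. The next lemma is a version of the formula of Merle and Teissier \cite{mt}.

\begin{lemma}\label{pg}
Let $f$ be nondegenerate. Then $p_g(X(f,m))$ is the number of pairs $(u,c)$ with $u\in\Lambda^+$ and $1\leq c\leq m-1$ such that $\frac mc u$ is not an interior point of $\Gamma$. If none of the points $\frac mc u$ lies on $\partial\Gamma$, then the link of $X(f,m)$ is a rational homology sphere.
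\end{lemma}

\begin{proof}
By Laufer \cite{lau}, $p_g$ is the codimension of the square integrable forms in the space of holomorphic $2$-forms on a punctured neighborhood of the singular point. The square integrable forms are those which extend holomorphically to a resolution. Under the deck group of $X(f,m)\to Z$, every form splits into eigencomponents
$$\frac{\theta}{w^c},\qquad 0\leq c\leq m-1,\qquad \theta=\sum_{u\in\Lambda^+}h_u\chi^u\,\frac{dx\wedge dy}{xy}.$$

Take a toric resolution of $Z$ which refines the normal fan of $\Gamma$. By nondegeneracy, the divisor of $f$ on it has normal crossings, and its non-exceptional part is reduced. Along the exceptional curve $E_\nu$ with weight vector $\nu$, the function $f$ has order $o_\nu=\min_\Gamma\langle\,\cdot\,,\nu\rangle$. The form $\theta$ has order $\theta_\nu-1$, where $\theta_\nu=\min\{\langle u,\nu\rangle:h_u\neq0\}$. Since $c<m$, the density $|\theta|^2|f|^{-2c/m}$ is integrable if and only if $\theta_\nu>c\,o_\nu/m$ for every $\nu$. This always holds for $c=0$. For $c>0$ it says that $\frac mcu$ is interior to $\Gamma$ whenever $h_u\neq0$. The formula for $p_g$ follows.

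Now take an equivariant good resolution of $X(f,m)$ which dominates the toric one, with reduced exceptional divisor $E$ and canonical sheaf $\omega$. Along a curve lying over $E_\nu$ with ramification index $r$, the form $\theta/w^c$ has order $r(\theta_\nu-c\,o_\nu/m)-1$. If $c>0$ and this form has at most simple poles along $E$, then $\frac mcu\in\Gamma$ whenever $h_u\neq0$. Under the last hypothesis of the lemma these points are interior, so the form is holomorphic. Thus $H^0(\omega(E))=H^0(\omega)$. As $H^1(\omega)=0$ by Grauert--Riemenschneider, we get $H^0(E,\omega_E)=0$. So $E$ is a tree of rational curves, and the link is a rational homology sphere.
\end{proof}

We can now prove the first theorem of the introduction.

\begin{theorem}\label{main}
For every $N\geq 2$ there are coprime integers $n>q>0$ with the following property. For each $m\geq3$ prime to $2n$, the singularity
$$\{x^{4n}+y^{4n}=w^m\}/\mu_n(1,q,0)$$
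has $N$ simply-connected Milnor fibers which are homeomorphic relative to the boundary and have pairwise non-diffeomorphic interiors. Its link is a Seifert fibered rational homology sphere.
\end{theorem}

\begin{proof}
The proof has four parts. The first three apply to general $f$ and $m$, and will be used again in Section~\ref{sec:small}.\\

\textbf{\underline{Part 1}.} \emph{Rational blowdowns with different Chern classes}: Choose distinct odd primes $\ell_1,\dots,\ell_N$, put $P=2\ell_1\cdots\ell_N$, and set
$$p_{2j-1}=\ell_j,\qquad p_{2j}=P-\ell_j\qquad(1\leq j\leq N).$$
Then $\ell_j$ divides $p_i$ exactly when $i\in\{2j-1,2j\}$. Let $Z$ be the cyclic quotient singularity whose resolution chain is
\begin{equation}\label{chain}
E_0,\ C_{p_1},\ E_1,\ C_{p_2},\ \dots,\ E_{2N-1},\ C_{p_{2N}},\ E_{2N}.
\end{equation}
Here $E_i$ is a single curve of self-intersection $-d_i$, and each $C_{p}$ begins with its curve of self-intersection $-(p+2)$. Let $M_j$ be the Milnor fiber of $Z$ obtained by rationally blowing down all the chains $C_{p_i}$ \emph{except} those with $i=2j-1$ and $i=2j$.

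\begin{lemma}\label{choose}
The integers $d_i\geq3$ can be chosen so that, for every $j$, the manifold $M_j$ is simply-connected, has $b_2(M_j)=2N+P-1$, contains a smoothly embedded sphere of self-intersection $-(\ell_j+2)$, and has $c_1(M_j)$ divisible by $\ell_j$.
\end{lemma}

\begin{proof}
We use Lemma~\ref{blow}. The remaining curves are the $2N+1$ curves $E_i$ and the $P-2$ curves of the two chains that are kept. This gives the first two assertions. The curves of the kept chains are disjoint from the chains that are blown down, so they survive in $M_j$. The first curve of $C_{p_{2j-1}}$ is the required sphere.

A curve $E$ in a kept chain has $\widehat E=E$, and $K\cdot E$ is $0$, $\ell_j$ or $P-\ell_j$. All three are divisible by $\ell_j$. For the other remaining curves,
$$K\cdot\widehat E_i=d_i-2+r_{ij},$$
where $r_{ij}\in\Z_{(\ell_j)}$ does not depend on $d_0,\dots,d_{2N}$. By the Chinese remainder theorem, we can choose $d_i\geq3$ with $d_i\equiv2-r_{ij}\pmod{\ell_j}$ for all $j$ at once.
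\end{proof}

We fix such a choice, which determines $n$ and $q$. Given $f$ and $m$, let $W_j$ be the Milnor fiber of $X(f,m)$ obtained from $M_j$ by Proposition~\ref{susp}.\\

\textbf{\underline{Part 2}.} \emph{The homeomorphism type}: The following lemma holds for any cyclic quotient singularity $Z$. It applies to the manifolds $M_j$, whose intersection forms are odd because $\ell_j+2$ is odd.

\begin{lemma}\label{same}
Let $M$ and $M'$ be simply-connected Milnor fibers of $Z$ with odd intersection forms and $b_2(M)=b_2(M')\geq2$. Suppose that $X(f,m)$ has $p_g>0$ and that its link is a rational homology sphere. Then the associated Milnor fibers $W$ and $W'$ of $X(f,m)$ are homeomorphic relative to the boundary.
\end{lemma}

\begin{proof}
By Proposition~\ref{susp}, $W$ and $W'$ are simply-connected and have the same second Betti number. This number is at least $b_1(F)+4$, while the first homology of the link has $b_1(F)$ generators.

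For any smoothing of a normal surface singularity, the ranks of the positive part and of the radical of the intersection form add up to $2p_g$ \cite[Theorem 2.24]{ste}. The radical is zero here, so $b_2^+(W)=b_2^+(W')=2p_g>0$. In particular the signatures agree. Since $W$ and $W'$ contain the odd negative definite manifolds $M$ and $M'$, their forms are odd and indefinite. Proposition~\ref{homeo} now applies.
\end{proof}

\textbf{\underline{Part 3}.} \emph{The smooth structures}: We compare the embedded spheres of odd self-intersection.

\begin{lemma}\label{diff}
For all $f$ and $m$, the interiors of $W_1,\dots,W_N$ are pairwise non-diffeomorphic.
\end{lemma}

\begin{proof}
Let $S$ be a smoothly embedded sphere in the interior of $W_j$ with $S\cdot S$ odd. Since $c_1(W_j)$ is characteristic, $\langle c_1(W_j),S\rangle$ is odd, hence nonzero. It is divisible by $\ell_j$, by Lemma~\ref{choose} and Proposition~\ref{susp}(4). Theorem~\ref{LM}(a) therefore gives
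$$S\cdot S\leq-(\ell_j+2).$$
Equality is attained by the sphere in $M_j\subset W_j$. So $\ell_j+2$ is the least odd value of $|S\cdot S|$ among smoothly embedded spheres. This number is an invariant of the interior as an unoriented smooth manifold, and the primes $\ell_j$ are distinct.
\end{proof}

\textbf{\underline{Part 4}.} \emph{The choice of the function}: Take $f=x^{4n}+y^{4n}$, so that $X(f,m)$ is the singularity in the statement. It is weighted homogeneous, and hence its link is Seifert fibered. The function $f$ is nondegenerate, and $\Gamma$ is the part of the quadrant where $\alpha+\beta\geq4n$.

If $\frac mc(\alpha+\beta)=4n$, then $m$ divides $4nc$. This is impossible, since $m$ is prime to $4n$ and $0<c<m$. For $u=(n,n)$ and $c=m-1$ we have $\frac mc\cdot2n\leq3n$, so $\frac mcu\notin\Gamma$. By Lemma~\ref{pg}, the link is a rational homology sphere and $p_g>0$. Lemmas~\ref{same} and \ref{diff} complete the proof of Theorem~\ref{main}.
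\end{proof}

\section{Exotic Milnor fibers of smaller singularities}\label{sec:small}

In this section we make the examples smaller in two different senses. First we lower the geometric genus to one, so that the Milnor fibers have $b_2^+=2$. This is the least positive value possible when the link is a rational homology sphere.

\begin{theorem}\label{elliptic}
For every $N\geq2$ there is a normal surface singularity of geometric genus one, whose link is a rational homology sphere, with $N$ simply-connected Milnor fibers which are homeomorphic relative to the boundary and have pairwise non-diffeomorphic interiors.
\end{theorem}

\begin{proof}
Let $Z$ be given by the chain \eqref{chain} and Lemma~\ref{choose}. By Lemmas~\ref{same} and \ref{diff}, it suffices to find $f$ such that $X(f,4)$ has $p_g=1$ and its link is a rational homology sphere.

Write $n/(n-q)=[a_1,\dots,a_s]$ with all $a_i\geq2$. The semigroup $\Lambda\cap\Z^2_{\geq0}$ has generators $u_0=(n,0),u_1,\dots,u_{s+1}=(0,n)$ which satisfy
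$$u_{i-1}+u_{i+1}=a_iu_i\qquad(1\leq i\leq s).$$
The first two entries of the expansion of $n/q$ are $d_0$ and $\ell_1+2$, and both are at least $3$. By Riemenschneider's point rule \cite{rie}, it follows that $a_k=3$ for $k=d_0-1$. Let $f$ be a general linear combination of the monomials $\chi^{u_i}$ with $i\neq k$. Then $f$ is nondegenerate.

Let $\lambda$ be the linear function with $\lambda(u_{k-1})=\lambda(u_{k+1})=1$, so that $\lambda(u_k)=2/3$. Since all $a_i\geq2$, the values $\lambda(u_i)$ increase as $i$ moves away from $k$. Hence $\lambda\geq1$ on $\Gamma$. The midpoint $\frac32u_k$ of $u_{k-1}$ and $u_{k+1}$ belongs to $\Gamma$. So $\tau u_k$ lies outside $\Gamma$ for $\tau<3/2$, and in the interior of $\Gamma$ for $\tau>3/2$.

Any other point $u\in\Lambda^+$ lies in $\Gamma$. Indeed, it is either a sum of generators involving some $u_i$ with $i\neq k$, or a multiple $\tau u_k$ with $\tau\geq2$. Therefore $\frac4cu$ is interior to $\Gamma$ for $c=1,2,3$. Of the points $4u_k$, $2u_k$ and $\frac43u_k$, the first two are interior and the last is outside $\Gamma$. Lemma~\ref{pg} gives the result.
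\end{proof}

The integer $n$ produced by \eqref{chain} is very large, even for $N=2$. Proposition~\ref{rigid} allows us to do without the distinguished spheres, and then a chain of three curves is enough.

\begin{theorem}\label{small}
The singularity $\{x^{101}+y^{101}=w^2\}/\mu_{101}(1,27,0)$ has two simply-connected Milnor fibers with $b_2=104$ which are homeomorphic but not diffeomorphic.
\end{theorem}

\begin{proof}
We have $101/27=[4,4,7]$. Call the three exceptional curves $E_1,E_2,E_3$. For $j=1,2$, let $M_j$ be the Milnor fiber of $Z$ obtained by rationally blowing down $E_j$, which is a chain $C_2$. By Lemma~\ref{blow}, both manifolds are simply-connected and negative definite with $b_2=2$. Their forms have determinant $101$. They are odd, because an even form of rank two has determinant $0$ or $3$ modulo $4$.

For $M_1$ we have $\widehat E_2=E_2+\frac14E_1$ and $\widehat E_3=E_3$, so
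$$K\cdot\widehat E_2=\tfrac52,\qquad K\cdot\widehat E_3=5.$$
For $M_2$ we have $\widehat E_3=E_3+\frac14E_2$, so $K\cdot\widehat E_3=\frac{11}2$. Thus $c_1(M_1)$ is divisible by $5$ and $c_1(M_2)$ is not.

Take $f=x^{101}+y^{101}$ and $m=2$, and let $W_1$ and $W_2$ be the resulting Milnor fibers. The surface $F$ is a free quotient of the affine Fermat curve of degree $101$. Its Euler characteristic is $(1-100^2)/101=-99$, so $b_1(F)=100$ and $b_2(W_j)=104$. The equation $2(\alpha+\beta)=101$ has no integer solution, and $u=(20,3)\in\Lambda^+$ satisfies $2u\notin\Gamma$. By Lemmas~\ref{pg} and \ref{same}, the manifolds $W_1$ and $W_2$ are homeomorphic.

The link of $\{x^{101}+y^{101}=w^2\}$ is Seifert fibered over a sphere with $101$ cone points of order two. The base orbifold of our link is a finite quotient of this one, so it is hyperbolic. By Proposition~\ref{susp}(4), the class $c_1(W_1)$ is divisible by $5$ and $c_1(W_2)$ is not. Proposition~\ref{rigid} shows that $W_1$ and $W_2$ are not diffeomorphic.
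\end{proof}

Our method does not decide whether a rational or a Gorenstein singularity can have exotic Milnor fibers. In the first case the intersection forms are definite, so Proposition~\ref{homeo} does not apply. In the second case the first Chern class of every Milnor fiber vanishes.

\begin{thebibliography}{99}

\bibitem{am} S. Akbulut and R. Matveyev, \emph{Exotic structures and adjunction inequality}, Turkish J. Math. 21 (1997), 47--53.

\bibitem{aems} A. Akhmedov, J. B. Etnyre, T. E. Mark and I. Smith, \emph{A note on Stein fillings of contact manifolds}, Math. Res. Lett. 15 (2008), 1127--1132.

\bibitem{ao} A. Akhmedov and B. Ozbagci, \emph{Singularity links with exotic Stein fillings}, J. Singul. 8 (2014), 39--49; arXiv:1206.2468.

\bibitem{ao2} A. Akhmedov and B. Ozbagci, \emph{Exotic Stein fillings with arbitrary fundamental group}, Geom. Dedicata 195 (2018), 265--281.

\bibitem{bnp} R. \.I. Baykur, A. N\'emethi and O. Plamenevskaya, \emph{Stein fillings vs. Milnor fibers}, arXiv:2403.12216.

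\bibitem{bc} K. Behnke and J. A. Christophersen, \emph{M-resolutions and deformations of quotient singularities}, Amer. J. Math. 116 (1994), 881--903.

\bibitem{bo} M. Boileau and J.-P. Otal, \emph{Scindements de Heegaard et groupe des hom\'eotopies des petites vari\'et\'es de Seifert}, Invent. Math. 106 (1991), 85--107.

\bibitem{boy} S. Boyer, \emph{Simply-connected $4$-manifolds with a given boundary}, Trans. Amer. Math. Soc. 298 (1986), 331--357.

\bibitem{cnp} C. Caubel, A. N\'emethi and P. Popescu-Pampu, \emph{Milnor open books and Milnor fillable contact $3$-manifolds}, Topology 45 (2006), 673--689.

\bibitem{fs} R. Fintushel and R. J. Stern, \emph{Rational blowdowns of smooth $4$-manifolds}, J. Differential Geom. 46 (1997), 181--235.

\bibitem{fmm} R. Friedman, B. Moishezon and J. W. Morgan, \emph{On the $C^\infty$ invariance of the canonical classes of certain algebraic surfaces}, Bull. Amer. Math. Soc. 17 (1987), 283--286.

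\bibitem{gs} R. E. Gompf and A. I. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{kn} L. H. Kauffman and W. D. Neumann, \emph{Products of knots, branched fibrations and sums of singularities}, Topology 16 (1977), 369--393.

\bibitem{ksb} J. Koll\'ar and N. I. Shepherd-Barron, \emph{Threefolds and deformations of surface singularities}, Invent. Math. 91 (1988), 299--338.

\bibitem{lau} H. B. Laufer, \emph{On rational singularities}, Amer. J. Math. 94 (1972), 597--608.

\bibitem{le} L\^e D\~ung Tr\'ang, \emph{Some remarks on relative monodromy}, in Real and complex singularities (Oslo, 1976), Sijthoff and Noordhoff, 1977, 397--403.

\bibitem{lis} P. Lisca, \emph{On symplectic fillings of lens spaces}, Trans. Amer. Math. Soc. 360 (2008), 765--799.

\bibitem{lm} P. Lisca and G. Mati\'c, \emph{Tight contact structures and Seiberg--Witten invariants}, Invent. Math. 129 (1997), 509--525.

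\bibitem{loo} E. Looijenga, \emph{Isolated singular points on complete intersections}, London Math. Soc. Lecture Note Ser. 77, Cambridge Univ. Press, 1984.

\bibitem{mt} M. Merle and B. Teissier, \emph{Conditions d'adjonction, d'apr\`es Du Val}, in S\'eminaire sur les singularit\'es des surfaces, Lecture Notes in Math. 777, Springer, 1980.

\bibitem{mil} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Stud. 61, Princeton Univ. Press, 1968.

\bibitem{npp} A. N\'emethi and P. Popescu-Pampu, \emph{On the Milnor fibres of cyclic quotient singularities}, Proc. Lond. Math. Soc. 101 (2010), 554--588.

\bibitem{npp2} A. N\'emethi and P. Popescu-Pampu, \emph{On the Milnor fibers of sandwiched singularities}, Int. Math. Res. Not. (2010), 1041--1061.

\bibitem{nik} V. V. Nikulin, \emph{Integral symmetric bilinear forms and some of their applications}, Math. USSR Izv. 14 (1980), 103--167.

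\bibitem{ppsu} H. Park, J. Park, D. Shin and G. Urz\'ua, \emph{Milnor fibers and symplectic fillings of quotient surface singularities}, Adv. Math. 329 (2018), 1156--1230.

\bibitem{pin} H. Pinkham, \emph{Deformations of algebraic varieties with $G_m$ action}, Ast\'erisque 20 (1974).

\bibitem{ps} O. Plamenevskaya and L. Starkston, \emph{Unexpected Stein fillings, rational surface singularities and plane curve arrangements}, Geom. Topol. 27 (2023); arXiv:2006.06631.

\bibitem{rie} O. Riemenschneider, \emph{Deformationen von Quotientensingularit\"aten (nach zyklischen Gruppen)}, Math. Ann. 209 (1974), 211--248.

\bibitem{sal} M. Salvetti, \emph{On the number of non-equivalent differentiable structures on $4$-manifolds}, Manuscripta Math. 63 (1989), 157--171.

\bibitem{sco} P. Scott, \emph{Homotopy implies isotopy for some Seifert fibre spaces}, Topology 24 (1985), 341--351.

\bibitem{ste} J. H. M. Steenbrink, \emph{Mixed Hodge structures associated with isolated singularities}, Proc. Sympos. Pure Math. 40, Part 2, Amer. Math. Soc., 1983, 513--536.

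\bibitem{wal} F. Waldhausen, \emph{Eine Klasse von $3$-dimensionalen Mannigfaltigkeiten I, II}, Invent. Math. 3 (1967), 308--333, and 4 (1967), 87--117.

\end{thebibliography}

\end{document}
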